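\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cchar}{char}
\DeclareMathOperator{\dist}{dist}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\RP{\mathbb{RP}}
\def\cA{\mathcal{A}}
\def\CO{\mathcal{CO}}
\def\wt{\widetilde}

\title{Lagrangian tori and quasimorphisms on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $n\ge 2$ the Entov--Polterovich quasimorphisms of $\Ham(\CP^n)$, taken over fields of varying characteristic, span an infinite-dimensional space. Hence Hofer's metric has quasi-flats of every dimension. The proof uses the universal local system to decide over which fields a monotone Lagrangian torus is heavy.
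\end{abstract}

\tableofcontents

\section{Introduction}

Much of what is known about the large scale geometry of Hamiltonian diffeomorphism groups originates in the Calabi quasimorphism of Entov and Polterovich \cite{EP03}, whose first examples live on $\Ham(\CP^n)$. Since it is Lipschitz for Hofer's metric, it detects one unbounded direction in the group. To detect more directions one needs more quasimorphisms.

For $S^2\times S^2$ and many other toric manifolds, infinitely many independent ones come from bulk deformations and symplectic reduction \cite{FOOO19}, \cite{Bor13}. For $S^2$, Kapovich and Polterovich asked whether the group is quasi-isometric to a line. Quasi-flats of every dimension were found in \cite{CGHS}, \cite{PS23}, and infinitely many independent Hofer--Lipschitz quasimorphisms in \cite{CGHMSS}. These arguments draw on large families of disjoint rigid Lagrangians, and no such family is known in $\CP^n$ for $n\ge2$. The following question is the subject of this paper.

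\begin{question}\label{q:main}
Let $n\ge 2$. Is the space of homogeneous quasimorphisms on $\Ham(\CP^n)$ infinite-dimensional? Does Hofer's metric have quasi-flats of every dimension?
\end{question}

Our approach comes from the work of Mak and Wu on Dehn twists along spherical space forms $P=S^n/\Gamma$ \cite{MW18}. Their idea is that a symplectomorphism built from the geodesic flow near $P$ is seen by Floer theory through one object, namely $P$ with its universal local system $\K[\Gamma]$. The outcome is an algebraic formula that holds over every field, but whose meaning changes with the characteristic. We apply this idea to the geodesic flow of a flat torus, where $\K[\Gamma]$ is a ring of Laurent polynomials.

The simplest effect of the characteristic is already visible on $\RP^n\subset\CP^n$. It has non-zero Floer cohomology in characteristic $2$, and it is disjoint from a torus with non-zero Floer cohomology in characteristic $0$. The closest earlier work is that of Kawamoto and Shelukhin \cite{KS23}, who proved that spectral invariants of $\CP^n$ over different fields can differ by unbounded amounts. In $\CP^3$, the Chiang Lagrangian singles out the prime $5$ \cite{EL15}. To our knowledge, only finitely many independent quasimorphisms were known on $\Ham(\CP^n)$ for any given $n\ge2$.

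To state the result, put $\K_0=\C$ and $\K_\ell=\overline{\mathbb{F}}_\ell$ for a prime $\ell$. Let $\mu_\ell:\Ham(\CP^n)\to\R$ be the Entov--Polterovich quasimorphism defined over $\K_\ell$ (see Section \ref{ss:spectral}).

\begin{thm}\label{t:main}
There are primes $\ell_1,\ell_2,\dots$ such that, for every $n\ge2$, the quasimorphisms $\mu_0,\mu_{\ell_1},\mu_{\ell_2},\dots$ are linearly independent. In particular, the space of Hofer--Lipschitz homogeneous quasimorphisms on $\Ham(\CP^n)$ is infinite-dimensional.
\end{thm}

\begin{corr}\label{c:flats}
For all $n\ge 2$ and $N\ge1$, there is a quasi-isometric embedding of $\R^N$ into $\Ham(\CP^n)$ with Hofer's metric. In particular, this metric has infinite asymptotic dimension.
\end{corr}

Both parts of Question \ref{q:main} therefore have a positive answer. The Floer theoretic input is a criterion for heaviness in the sense of \cite{EP09} (Definition \ref{d:heavy}). Let $W_T$ denote the Laurent polynomial that counts Maslov index $2$ discs on a monotone torus $T$.

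\begin{thm}\label{t:heavy}
Let $T$ be a monotone Lagrangian torus in a closed simply connected symplectic manifold, and let $\K$ be an algebraically closed field. Then $T$ is heavy over $\K$ if and only if $W_T$ has a critical point over $\K$.
\end{thm}

The ``if'' part is well known \cite{BC09}, \cite{FOOO19}, \cite{LZ18}. We need the converse, because it turns a \emph{vanishing} statement in characteristic $\ell$ into a Hamiltonian that distinguishes $\mu_\ell$ from $\mu_0$. The converse fits the expectation that the symplectic cohomology of a neighborhood of $T$ is deformed by $W_T$ \cite{Ton19}, \cite{BSV22}, and that the deformed theory detects heaviness \cite{MSV24}. Our proof is direct and does not use those results. It follows the strategy of \cite{MW18}, comparing curves near $T$ with curves in the cotangent bundle, but an energy estimate replaces neck-stretching.

\subsection*{Examples and further directions}

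We apply Theorem \ref{t:heavy} to a sequence $T_0,T_1,\dots$ of Vianna's tori in $\CP^2$ \cite{Via16} and to their lifts to $\CP^n$. The relevant primes are the divisors of the integers
\begin{equation}\label{eq:sequence}
a_0=a_1=1,\qquad a_{k+1}a_{k-1}=a_k^3+1,
\end{equation}
which begin $1,1,2,9,365,5403014$. For a prime $\ell\neq3$, the torus $T_k$ turns out to be heavy over $\K_\ell$ exactly when $\ell\nmid a_ka_{k+1}$.

\begin{itemize}
\item $T_1$ is the Chekanov torus. It is not heavy in characteristic $2$, as its disjointness from $\RP^2$ also shows.
\item $T_3$ is heavy in characteristics $0$ and $2$, but not in characteristics $5$ and $73$. As $a_5=2\cdot61\cdot67\cdot661$, one can take $\ell_1,\ell_2,\ell_3=2,5,61$ in Theorem \ref{t:main}.
\item We do not know whether the $\mu_\ell$ for \emph{all} primes are independent, nor whether the embeddings in Corollary \ref{c:flats} can be chosen to be homomorphisms.
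\end{itemize}

Section \ref{s:floer} recalls spectral invariants and Floer theory with the universal local system. Section \ref{s:local} localizes the Floer complex near a torus and proves Theorem \ref{t:heavy}. Section \ref{s:arith} finds the critical points of the potentials of the tori $T_k$ and of their lifts. Theorem \ref{t:main} and Corollary \ref{c:flats} are deduced in Section \ref{s:indep}. Signs are discussed in Appendix \ref{s:signs}.

\bigskip
\noindent{\bf Standing notation.}
\begin{itemize}
\item $\K$ is an algebraically closed field.
\item $(M^{2n},\omega)$ is closed and simply connected, $T\subset M$ is a monotone Lagrangian torus with a spin structure, and $\Gamma=\pi_1(T)$.
\item $m(\beta)$ is half the Maslov index of $\beta\in H_2(M,T)$, and $\omega(\beta)=\kappa\, m(\beta)$ with $\kappa>0$.
\item $z^v\in\K[\Gamma]$ is the monomial corresponding to $v\in\Gamma$.
\item $q$ is a formal variable of degree $2$ and action $\kappa$. The action $\cA(y)$ of a cochain is the least action of its terms, and $\cA(0)=+\infty$.
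\end{itemize}

\section{Floer theory with the universal local system}\label{s:floer}

This section fixes conventions and states the standard facts that we use. It ends with the easy half of Theorem \ref{t:heavy}.

\subsection{Spectral invariants}\label{ss:spectral}

Let $H:S^1\times M\to\R$ be non-degenerate, with $\iota_{X_H}\omega=-dH$. The Floer complex $CF^*(H)$ is the $\K[q^{\pm1}]$-module generated by $1$-periodic orbits $x$ with capping discs $w$, subject to $(x,w\#A)=q^{-c_1(A)}(x,w)$. The action is
\[
\cA(x,w)=\int_0^1H_t(x(t))\,dt-\int_w\omega .
\]
The grading is such that a critical point of a $C^2$-small Morse function, with its constant cap, has degree equal to its Morse index. The differential counts solutions of
\begin{equation}\label{eq:floer}
\partial_su+J(\partial_tu-X_H)=0
\end{equation}
on $\R\times S^1$, with input at $s=+\infty$, and it does not decrease the action. Counting planes gives the unit $e_H\in CF^0(H)$, a cocycle with $\cA(e_H)\ge\min H$. Put
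\[
c_\K(H)=\max\{\cA(y): y\in CF^0(H)\text{ is cohomologous to }e_H\}.
\]
We have $|c_\K(H)-c_\K(H')|\le\|H-H'\|_{C^0}$, so $c_\K$ extends to all Hamiltonians. It is superadditive under composition of Hamiltonian paths \cite{Oh05}. For autonomous $H$ it follows that
\begin{equation}\label{eq:zeta}
\zeta_\K(H):=\lim_{N\to\infty}\frac{c_\K(NH)}{N}\ \ge\ c_\K(H).
\end{equation}

\begin{defn}\label{d:heavy}
$T$ is {\bf heavy over} $\K$ if $\zeta_\K(H)\le\max_TH$ for all $H\in C^\infty(M)$.
\end{defn}

In homological notation $c_\K(H)=-c([M],-H)$, so this is heaviness with respect to the fundamental class as defined in \cite{EP09}.

Now let $M=\CP^n$. For a mean zero Hamiltonian $F$, let $F^{\#N}$ generate the $N$-th power of its flow.

\begin{thm}[\cite{EP03}; see also \cite{KS23}]\label{t:EP}
The formula $\mu_\K(\phi_F^1)=\lim_N c_\K(F^{\#N})/N$ defines a homogeneous quasimorphism on $\Ham(\CP^n)$ that is $1$-Lipschitz for Hofer's metric.
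\end{thm}

The ground field in \cite{EP03} is $\C$. The proof of the quasimorphism property on the universal cover uses only Poincar\'e duality and the invertibility of non-zero homogeneous elements of quantum cohomology, and both hold over any field. Descent to $\Ham(\CP^n)$ is also independent of the field. Indeed, if $F$ generates a loop then its orbits form one connected family. After a small perturbation, the actions of the degree $0$ generators lie in an interval whose length is bounded independently of $F$. Hence $c_\K-c_\C$ is bounded on loops, and $\mu_\K=\mu_\C=0$ there.

We abbreviate $\mu_{\K_\ell},\zeta_{\K_\ell}$ to $\mu_\ell,\zeta_\ell$. For autonomous $H$ with mean value $\langle H\rangle$,
\begin{equation}\label{eq:muzeta}
\mu_\K(\phi_H^t)=t\,(\zeta_\K(H)-\langle H\rangle)\qquad\text{for all }t\in\R .
\end{equation}
In particular $\zeta_\K(-H)=-\zeta_\K(H)$ on $\CP^n$. Therefore,
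\begin{equation}\label{eq:superheavy}
\text{if $T\subset\CP^n$ is heavy over $\K$ and $H|_T=0$, then }\zeta_\K(H)=0 .
\end{equation}

\subsection{The universal local system}

Let $n_\beta\in\Z$ be the signed count of holomorphic discs in the class $\beta$ whose boundary passes through a generic point of $T$. The potential of $T$ is
\[
W_T=\sum_{m(\beta)=1}n_\beta\, z^{\partial\beta}\in\Z[\Gamma].
\]
A \emph{critical point over} $\K$ is a critical point of the induced function on $\Hom(\Gamma,\K^\times)$.

The universal local system on $T$ has fiber $\K[\Gamma]$ and monodromy $z^v$ along $v$. Since $\Gamma$ is abelian, we regard it as a local system of rank one over the ring $\K[\Gamma]$. For a perfect Morse function, its pearl complex \cite{BC09}, \cite{BC12} is
\[
C^*(T)=H^*(T;\K)\otimes\K[\Gamma][q^{\pm1}],\qquad d=q\,\partial_1+q^2\partial_2+\cdots ,
\]
where $\partial_j$ is $\K[\Gamma]$-linear and lowers the degree in $H^*(T;\K)$ by $2j-1$. Terms involving $q^k$ have action $\kappa k$. Note that
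\begin{equation}\label{eq:pearlaction}
\text{terms of degree $0$ have action $\le0$, and terms of degree $-1$ have action $\le-\kappa$.}
\end{equation}
We use two facts from \cite[Section 3.3]{BC12}. First, up to an overall sign,
\begin{equation}\label{eq:d1}
\partial_1\alpha=\sum_\beta n_\beta\,\langle\alpha,\partial\beta\rangle\, z^{\partial\beta}\qquad\text{for }\alpha\in H^1(T;\K).
\end{equation}
Second, the specialization of $d$ at a critical point of $W_T$ is zero.

\begin{lemma}\label{l:null}
If $W_T$ has a critical point over $\K$, then $1\in C^0(T)$ is not exact. If it has none, then $\partial_1\xi=1$ for some $\xi\in H^1(T;\K)\otimes\K[\Gamma]$.
\end{lemma}

\begin{proof}
The first claim follows by specializing at the critical point. By \eqref{eq:d1}, the image of $\partial_1$ in $\K[\Gamma]$ is the ideal generated by the logarithmic derivatives of $W_T$. The second claim is then the Nullstellensatz.
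\end{proof}

\subsection{The closed-open map}

There is a degree zero chain map
\[
\CO:CF^*(H)\to C^*(T),
\]
see \cite{Alb08}, \cite{BC09}, \cite{Zap15}. It counts solutions $u$ of \eqref{eq:floer} on $[0,\infty)\times S^1$ with boundary on $T$, followed by a pearly trajectory starting at $u(0,0)$. Each configuration is weighted by $z^v$, where $v$ is its total boundary class. The energy identity gives
\begin{equation}\label{eq:C1}
\cA(\CO(y))\ge\cA(y)-\max\nolimits_{S^1\times T}H .
\end{equation}
The map is unital in the following filtered sense:
\begin{equation}\label{eq:C2}
\CO(e_H)=1+d\eta,\qquad \cA(\eta)\ge\min H-\max\nolimits_{S^1\times T}H .
\end{equation}
Here $\eta$ is obtained by gluing the plane to the half-cylinder and multiplying the Hamiltonian term by a parameter $\tau\in[0,1]$. A solution at parameter $\tau$ has output of action at least $\tau(\min H-\max_{S^1\times T}H)$, which gives the bound.

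\begin{corr}\label{c:if}
If $W_T$ has a critical point over $\K$, then $T$ is heavy over $\K$.
\end{corr}

\begin{proof}
Suppose that $H$ is non-degenerate and $c_\K(H)>\max_{S^1\times T}H$. By \eqref{eq:C1} and \eqref{eq:pearlaction}, $\CO$ kills some cocycle cohomologous to $e_H$. Then $1$ is exact by \eqref{eq:C2}, contradicting Lemma \ref{l:null}. Thus $c_\K(H)\le\max_{S^1\times T}H$ for non-degenerate $H$, and for all $H$ by continuity. Now apply this to the multiples of an autonomous $H$.
\end{proof}

\section{Localization near a torus}\label{s:local}

The goal of this section is the other half of Theorem \ref{t:heavy}.

\begin{prop}\label{p:notheavy}
If $W_T$ has no critical point over $\K$, then there is $H'\in C^\infty(M)$ with $H'|_T=0$ and $\zeta_\K(H')>0$.
\end{prop}

The strategy is as follows. For a steep function of the distance to $T$, the orbits close to $T$ reproduce a large finite part of $C^*(T)$. We lift the primitive $\xi$ of Lemma \ref{l:null} to the Hamiltonian Floer complex, and use it to push the unit into positive action.

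\subsection{The Hamiltonian}

Write $T=\R^n/\Gamma$ with a flat metric, and choose a Weinstein neighborhood $U=\{|p|\le2\epsilon\}\subset T^*T$ with $\omega=d\lambda$, $\lambda=p\,d\theta$. Fix $\xi$ as in Lemma \ref{l:null}, and $R\ge0$ such that $\xi$ involves only monomials $z^v$ with $|v|\le R$.

Choose a slope $\sigma$ that is not the length of an element of $\Gamma$, and then $\delta>0$, such that
\begin{equation}\label{eq:choice}
\epsilon(\sigma-R)>n\kappa,\qquad \dist\big(\epsilon(\sigma-|v|),\kappa\Z\big)>3\delta\quad\text{for all $v\in\Gamma$ with }|v|<\sigma .
\end{equation}
Any generic large $\sigma$ will do. The second condition forces $3\delta<\kappa$. Let $H_0=\sigma\min(|p|,\epsilon)$, extended by the constant $\sigma\epsilon$ outside $U$.

For a small $r_0>0$, approximate $H_0$ on $U$ by $h(|p|)$, where $h$ is
\begin{itemize}
\item quadratic near $0$ and strictly convex on $[0,r_0)$, with $h(0)=h'(0)=0$,
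\item linear of slope $\sigma$ on $[r_0,\epsilon-r_0]$, and strictly concave on $(\epsilon-r_0,\epsilon)$,
\item linear of very small positive slope on $[\epsilon,2\epsilon]$.
\end{itemize}
Outside $U$, use a Morse function that is $C^2$-close to a constant. The orbits in $U$ form Morse--Bott tori of closed geodesics. For each $v\in\Gamma$ with $|v|<\sigma$ there is one torus in the convex region, and for $v\neq0$ there is a second one in the concave region. Perturb near these tori, using perfect Morse functions, to get a non-degenerate Hamiltonian $H$. We call its orbits \emph{inner}, \emph{outer} or \emph{exterior}, according to whether they lie in the convex region, in the concave region, or outside $U$.

\subsection{Gradings and actions}

A cap $w$ of an orbit $x\subset U$ defines a class in $H_2(M,U)=H_2(M,T)$, and $\int_w\omega=\int_x\lambda+\kappa\, m(w)$. So the generator $q^{m(w)}(x,w)$ does not depend on $w$, and we denote it by $x$. Its degree is the usual degree in $T^*T$, and its action is $\int H\,dt-\int_x\lambda$. Exterior orbits are given their constant caps.

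Taking $r_0$ and all perturbations small enough, we arrange that $\|H-H_0\|_{C^0}<\delta$ and that the actions are within $\delta$ of the values in the following table.
\[
\begin{array}{l|c|c}
\text{orbit}&\text{action}&\text{degree}\\\hline
\text{inner}&0&0,\dots,n\\
\text{outer, in the class }v&\epsilon(\sigma-|v|)&\text{not needed}\\
\text{exterior}&\sigma\epsilon&0,\dots,2n
\end{array}
\]
Call a cochain \emph{high} if its action is greater than $2\delta$.

\begin{lemma}\label{l:action}
Let $q^kx$ be a generator of degree $0$.
\begin{enumerate}
\item If $x$ is exterior, then $q^kx$ is high.
\item If $x$ is outer, then $q^kx$ is high or has action less than $-2\delta$. It is high if $k\ge0$, and also if $k=-1$ and the class of $x$ satisfies $|v|\le R$.
\item If $x$ is inner, then $k\le0$. If $k<0$, the action is less than $-2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $k\ge-n$, and $\sigma\epsilon-n\kappa>3\delta$ by \eqref{eq:choice} with $v=0$. In (2) the action is within $\delta$ of $\epsilon(\sigma-|v|)+\kappa k$. This number has absolute value greater than $3\delta$, and it is positive in the two stated cases. In (3) we have $2k=-\deg x\le0$, and $-\kappa+\delta<-2\delta$.
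\end{proof}

\subsection{No escape}

Choose $J$ to be of contact type near the hypersurfaces $|p|=\epsilon/2$ and $|p|=3\epsilon/2$, and generic elsewhere. This suffices for transversality, since no curve that we count is contained in these two thin neighborhoods.

Let $u$ be a Floer cylinder with input $x_+$ and output $x_-$ in $U$, or a half-cylinder with input $x_+$ in $U$. It contributes with the weight $q^{k(u)}$, where
\[
\kappa\,k(u)=\int u^*\omega-\int_{x_+}\lambda+\int_{x_-}\lambda
\]
and the last term is absent for a half-cylinder.

\begin{lemma}[No escape]\label{l:noescape}
Let $r\in\{\epsilon/2,3\epsilon/2\}$, and suppose that the asymptotic orbits of $u$ lie in $\{|p|<r\}$. Then $k(u)\ge0$. If $k(u)=0$, then the image of $u$ lies in $\{|p|\le r\}$.
\end{lemma}

\begin{proof}
This is the integrated maximum principle of \cite[Lemma 7.2]{AS10}. Take $r'$ slightly larger than $r$ such that $u$ is transverse to $\{|p|=r'\}$. Let $S$ be the preimage of the complement of $\{|p|<r'\}$, which is a compact surface. The rest of the domain is mapped into $U$, so Stokes' theorem gives
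\[
\kappa\,k(u)=\int_Su^*\omega-\int_{\partial S}u^*\lambda .
\]
The functions $H$ and $\lambda(X_H)$ are constant on $\{|p|=r'\}$, and $\int_{\partial S}dt=0$. Therefore
\[
\int_S|\partial_su|^2\,ds\,dt=\int_Su^*\omega-\int_{\partial S}H\,dt=\kappa\,k(u)+\int_{\partial S}\lambda\circ(du-X_H\otimes dt).
\]
The last integral is non-positive, because $J$ is of contact type and $|p|\circ u$ increases in the direction pointing into $S$. Hence $k(u)\ge0$.

If $k(u)=0$, then $\partial_su=0$ on $S$. Moving in the $s$-direction from an interior point of $S$, one could then never reach $\partial S$. As $S$ is compact, it is empty. Now let $r'$ tend to $r$.
\end{proof}

\subsection{The local contribution}

Let $G$ be the Hamiltonian on $T^*T$ that equals $H$ on $\{|p|\le\epsilon/2\}$ and is linear of slope $\sigma$ elsewhere. Its Floer complex $(CF^*(G),d_0)$ is the $\K$-vector space spanned by the inner orbits. Applying Lemma \ref{l:noescape} with $r=\epsilon/2$, both in $M$ and in $T^*T$, we obtain two statements about $y\in CF^*(G)\subset CF^*(H)$.
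\begin{itemize}
\item The part of $dy$ that lies in $CF^*(G)$ is $d_0y$.
\item We have $\CO(y)=\sum_{k\ge0}q^k\CO_k(y)$, where $\CO_k$ lowers the degree by $2k$, and $\CO_0$ is the closed-open map of the zero section in $T^*T$.
\end{itemize}
In particular, for degree reasons,
\begin{equation}\label{eq:lowdegree}
\CO(y)=\CO_0(y)\qquad\text{if $y\in CF^*(G)$ has degree $0$ or $1$.}
\end{equation}

\begin{lemma}\label{l:viterbo}
For each $v\in\Gamma$ with $|v|<\sigma$, the map $\CO_0$ induces an isomorphism from the summand of $HF^*(G)$ in the class $v$ to $H^*(T;\K)\,z^v$. The other summands of $HF^*(G)$ vanish.
\end{lemma}

\begin{proof}
By Viterbo's theorem in the form proved in \cite{Abo15} (see also \cite{AbS15}), taking the boundary loops of half-cylinders on the zero section gives an isomorphism $SH^*(T^*T)\cong H_{n-*}(\mathcal{L}T;\K)$. Evaluation at a point identifies the component of the free loop space $\mathcal{L}T$ in the class $v$ with $T$, up to homotopy. After this identification and Poincar\'e duality, the isomorphism is the direct limit of the maps $\CO_0$.

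One can increase the slope by changing $G$ convexly in its linear region. This creates only orbits in classes of length greater than $\sigma$, and leaves the complex in a class $|v|<\sigma$ unchanged. So that summand has already reached its limit. Finally, $G$ has no orbits in the other classes.
\end{proof}

\subsection{Pushing up the unit}

\begin{proof}[Proof of Proposition \ref{p:notheavy}]
We first record that
\begin{equation}\label{eq:killhigh}
\CO\text{ vanishes on high cochains of degree }0,\qquad\text{and}\qquad \CO(e_H)=1 .
\end{equation}
The first statement follows from \eqref{eq:C1} and \eqref{eq:pearlaction}, since $H<\delta$ on $T$. For the second, the cochain $\eta$ in \eqref{eq:C2} has degree $-1$ and action at least $-2\delta>-\kappa$, so it is zero by \eqref{eq:pearlaction}.

By Lemma \ref{l:viterbo}, there is a $d_0$-cocycle $y_1\in CF^1(G)$, made of orbits in classes $|v|\le R$, with $\CO_0(y_1)=\xi$. Put $y=q^{-1}y_1\in CF^{-1}(H)$. By \eqref{eq:lowdegree},
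\begin{equation}\label{eq:COdy}
\CO(dy)=d\,\CO(y)=d(q^{-1}\xi)=\partial_1\xi=1 .
\end{equation}

We claim that $dy=y_0+(\text{high})$ for some $y_0\in CF^0(G)$. Consider a term $q^kx$ of $dy$. If $x$ is exterior, the term is high by Lemma \ref{l:action}(1). Otherwise Lemma \ref{l:noescape} with $r=3\epsilon/2$ gives $k\ge-1$, and there are two cases.
\begin{enumerate}
\item Suppose $k=-1$. Then the contributing cylinders stay in $U$, so the class of $x$ satisfies $|v|\le R$. If $x$ is outer, the term is high by Lemma \ref{l:action}(2). The terms with $x$ inner add up to $q^{-1}d_0y_1=0$.
\item Suppose $k\ge0$. If $x$ is outer, the term is high by Lemma \ref{l:action}(2). If $x$ is inner, then $k=0$ by Lemma \ref{l:action}(3).
\end{enumerate}
This proves the claim. Similarly, since $\cA(e_H)\ge\min H>-\delta$, Lemma \ref{l:action} shows that $e_H=e_0+(\text{high})$ for some $e_0\in CF^0(G)$.

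Now consider the cocycle
\[
e_H-dy=(e_0-y_0)+(\text{high}).
\]
The differential of a high cochain is high, whereas the generators of $CF^*(G)$ are not high. Hence $d_0(e_0-y_0)=0$. By \eqref{eq:lowdegree}, \eqref{eq:killhigh} and \eqref{eq:COdy}, we have $\CO_0(e_0-y_0)=1-1=0$. Lemma \ref{l:viterbo} then shows that $e_0-y_0$ is $d_0$-exact. As $CF^{-1}(G)=0$, it is zero.

Thus $e_H-dy$ is high, and $c_\K(H)>2\delta$. Choose $H'\in C^\infty(M)$ with $H'|_T=0$ and $\|H'-H_0\|_{C^0}<\delta$. Then $\zeta_\K(H')\ge c_\K(H')>0$ by \eqref{eq:zeta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:heavy}]
Combine Corollary \ref{c:if} and Proposition \ref{p:notheavy}.
\end{proof}

\section{Arithmetic of the potentials}\label{s:arith}

This section produces the tori to which Theorem \ref{t:heavy} will be applied. Recall the sequence $a_k$ from \eqref{eq:sequence}.

\begin{prop}\label{p:tori}
For every $n\ge2$ and $k\ge0$ there is a monotone Lagrangian torus $T_k^{(n)}\subset\CP^n$ with the following property. If $\cchar\K\neq3$, its potential has a critical point over $\K$ if and only if $a_ka_{k+1}\neq0$ in $\K$.
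\end{prop}

\subsection{Mutations}

We use the wall-crossing theorem of Pascaleff and Tonkonog \cite{PT20}, which realizes the mutations of \cite{GU10} by Vianna's tori \cite{Via16}. It concerns Lagrangian seeds. A seed consists of a monotone torus $T\subset\CP^2$ and Lagrangian discs attached to it, with boundary classes $\gamma_i\in\Gamma$. Write $\langle\cdot,\cdot\rangle$ for the intersection form on $\Gamma$, suitably oriented.

\begin{thm}[\cite{PT20}]\label{t:PT}
A seed can be mutated along its $j$-th disc, for any $j$. The result is a seed on a monotone torus $T'$, with an identification $\pi_1(T')=\Gamma$, such that $W_{T'}$ is obtained from $W_T$ by the substitution
\[
z^v\mapsto z^v(1+z^{\gamma_j})^{\langle\gamma_j,v\rangle}.
\]
The new classes are $\gamma_j'=-\gamma_j$ and $\gamma_i'=\gamma_i+\max(0,\langle\gamma_j,\gamma_i\rangle)\gamma_j$ for $i\ne j$.

The Clifford torus, with potential $z^{v_1}+z^{v_2}+z^{v_3}$ where $v_1+v_2+v_3=0$, carries a seed whose classes are $v_1-v_2$, $v_2-v_3$, $v_3-v_1$.
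\end{thm}

Define rational functions $x_j$ of two variables $x_0,x_1$, for all $j\in\Z$, by
\begin{equation}\label{eq:cluster}
x_{j-1}x_{j+1}=1+x_j^3,\qquad\text{and put}\qquad W=\frac{1+x_0^3+x_1^3}{x_0x_1}.
\end{equation}
The $x_j$ are the cluster variables of a rank two cluster algebra \cite{FZ02}.

\begin{lemma}\label{l:potential}
For each $k\ge0$ there is a monotone torus $T_k\subset\CP^2$ whose potential is $W$, expressed as a Laurent polynomial in $x_k,x_{k+1}$. Here $\pi_1(T_k)$ is identified with an index $3$ subgroup of $\Z^2$, and $z^{(i,j)}=x_k^ix_{k+1}^j$.
\end{lemma}

\begin{proof}
We prove by induction that, in addition, the intersection form is $\langle(i,j),(i',j')\rangle=(ji'-ij')/3$, and that $T_k$ carries a seed containing the classes $(0,3)$ and $(-3,0)$. For $k=0$ take the Clifford torus with $v_1=(-1,2)$, $v_2=(-1,-1)$ and $v_3=(2,-1)$.

Mutate $T_k$ along $\gamma=(0,3)$, and call the result $T_{k+1}$. Since $\langle\gamma,(i,j)\rangle=i$, the substitution is $x_k=x'(1+x_{k+1}^3)$, where $x'$ is the new first coordinate. Thus $x'=x_{k+2}^{-1}$. Since $\langle\gamma,(-3,0)\rangle<0$, the two classes become $(0,-3)$ and $(-3,0)$.

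Passing from the coordinates $(x',x_{k+1})$ to $(x_{k+1},x_{k+2})$ acts on exponents by $(i,j)\mapsto(j,-i)$. This preserves the formula for the intersection form, and takes the two classes to $(-3,0)$ and $(0,3)$.
\end{proof}

\subsection{Critical points}

Multiplying $x_{j-2}x_j=1+x_{j-1}^3$ by $x_{j+1}^3$ and using \eqref{eq:cluster} gives
\begin{equation}\label{eq:poly}
x_{j+2}=x_{j-2}x_{j+1}^3-3x_j^2-3x_j^5-x_j^8 .
\end{equation}
There is a symmetric formula for $x_{j-2}$. So every $x_j$ is an integer polynomial in any four consecutive ones. In particular $x_j\in\Z[x_0^{\pm1},x_1^{\pm1}]$, and $a_j=x_j(1,1)$ is a positive integer.

\begin{lemma}\label{l:critical}
Let $\cchar\K\neq3$. Then $W_{T_k}$ has a critical point over $\K$ if and only if $a_ka_{k+1}\neq0$ in $\K$. All its critical values are non-zero.
\end{lemma}

\begin{proof}
Let $B\subset\K(x_0,x_1)$ be the $\K$-algebra generated by all the $x_j$, and let $X=\Spec B$. The function $W=x_{-1}x_2-x_0^2x_1^2$ is regular on $X$. By \eqref{eq:cluster} and \eqref{eq:poly}, the open set $X_k=\{x_kx_{k+1}\neq0\}$ is the algebraic torus with coordinates $x_k,x_{k+1}$. The map $X_k\to\Hom(\pi_1(T_k),\K^\times)$ is an isogeny of degree $3$, hence \'etale and surjective. So it suffices to study the critical points of $W$ on $X_k$.

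We first show that they all lie in $X_0$. At a point with $x_0=0$ we have $x_{-1}x_1=1$, so $x_1\ne0$. The open set $\{x_1\neq0\}\subset X$ is the surface $x_0x_2=1+x_1^3$ in $\K\times\K^\times\times\K$, and on it $W=(x_0^2+x_2)/x_1$. The line through our point on which only $x_2$ varies lies in this surface, and $W$ has non-zero derivative along it. So the point is not critical. The case $x_1=0$ follows from the symmetry $x_j\mapsto x_{1-j}$.

On $X_0$ the critical point equations are $2x_0^3=1+x_1^3$ and $2x_1^3=1+x_0^3$. As $3\neq0$, they are equivalent to $x_0^3=x_1^3=1$. At these points $W=3/(x_0x_1)\neq0$.

By \eqref{eq:cluster}, multiplying $x_0$ and $x_1$ by cube roots of unity multiplies each rational function $x_j$ by a cube root of unity. So at each critical point, $x_j$ equals $a_j$ times a cube root of unity. The point therefore lies in $X_k$ if and only if $a_ka_{k+1}\neq0$ in $\K$.
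\end{proof}

\begin{lemma}\label{l:primes}
Infinitely many primes divide some $a_k$.
\end{lemma}

\begin{proof}
The sequence is strictly increasing for $k\ge1$. If only finitely many primes occurred, then $a_k^3$ and $a_k^3+1=a_{k-1}a_{k+1}$ would give infinitely many pairs of consecutive integers with all prime factors in a fixed finite set. St{\o}rmer's theorem \cite{Sto97} says that there are only finitely many such pairs.
\end{proof}

\subsection{Lifting to higher dimensions}

Let $n\ge3$. We lift tori by symplectic reduction, as was done for Vianna's tori by Chanda, Hirschi and Wang \cite{CHW24}.

Write points of $\CP^n$ as $[y:w]$ with $y\in\C^3$, $w\in\C^{n-2}$ and $|y|^2+|w|^2=n+1$, and give lines area $n+1$. Let $P=\{y=0\}$. The projection $\pi:\CP^n\setminus P\to\CP^2$ is the vector bundle $\mathcal{O}(1)^{\oplus(n-2)}$. The level set $Z=\{|w_i|=1\text{ for all }i\}$ is a principal torus bundle over $\CP^2$, and the reduced symplectic form gives lines area $3$.

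For a monotone torus $T\subset\CP^2$, put $\wt T=Z\cap\pi^{-1}(T)$. This is a Lagrangian torus, because the hyperplane class restricts to zero on $T$. Since $P$ has real codimension $6$, we have an isomorphism
\[
H_2(\CP^n,\wt T)\cong H_2(\CP^2,T)\oplus\Z^{n-2},\qquad\beta\mapsto(\pi_*\beta,d_1,\dots,d_{n-2}),
\]
where $d_i=\beta\cdot\{w_i=0\}$. Moreover
\begin{equation}\label{eq:maslov}
m(\beta)=m(\pi_*\beta)+d_1+\dots+d_{n-2}.
\end{equation}
The group is generated by discs in $Z$ and by the coordinate discs in a fiber of $\pi$. Area equals $m$ on both kinds, so $\wt T$ is monotone.

Let $\Lambda\in H_2(\CP^2,T)$ be the class of a line. A line in $\CP^n$ has class $(\Lambda,1,\dots,1)$. So a character of $\pi_1(\wt T)$ is a pair consisting of $\chi:H_2(\CP^2,T)\to\K^\times$ and $(t_i)\in(\K^\times)^{n-2}$, subject to
\begin{equation}\label{eq:constraint}
\chi(\Lambda)\,t_1\cdots t_{n-2}=1 .
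\end{equation}

\begin{lemma}\label{l:lift}
For fixed signs $\varepsilon_i\in\{\pm1\}$, we have $W_{\wt T}=\varepsilon_0\sum_\beta n_\beta\,\chi(\beta)+\sum_{i=1}^{n-2}\varepsilon_it_i$, where $n_\beta$ are the disc counts of $T$.
\end{lemma}

\begin{proof}
First take the standard complex structure. Write a holomorphic disc on $\wt T$ as $[y:w]$ with $y,w$ holomorphic. If $y$ has $b\ge1$ common zeros, dividing them out gives a holomorphic disc $\bar u$ on $T$, and the first component of the original class is $[\bar u]+b\Lambda$. Then $m\ge3$ by \eqref{eq:maslov}. So discs with $m=1$ avoid $P$.

Now let $J$ be a generic compatible almost complex structure on $\CP^2$ close to the standard one. The Chern connection of $\mathcal{O}(1)$ lifts it to $\CP^n\setminus P$. Interpolate to the standard structure in a small fixed neighborhood of $P$. Discs with $m=1$ have minimal area, so by Gromov compactness they avoid this neighborhood once $J$ is close enough to standard.

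Such a disc $u$ therefore consists of a $J$-holomorphic disc $\bar u$ on $T$ and $n-2$ holomorphic sections of $\bar u^*\mathcal{O}(1)$, with prescribed norm on the boundary. By \eqref{eq:maslov} there are two possibilities.
\begin{enumerate}
\item $m(\bar u)=1$ and no section vanishes. Each section exists and is unique up to a constant phase, by solving a Dirichlet problem for the logarithm of its norm. So $\bar u$ has exactly one lift through a given point of $\wt T$ above its boundary marked point.
\item $\bar u$ is constant, and $u$ is a coordinate disc in a fiber. For each $i$, one such disc passes through a given point.
\end{enumerate}
In both cases the linearized operator is an extension of that of $\bar u$ by operators on line bundles of non-negative Maslov index. Hence it is surjective. The signs in case (1) agree with those of $\bar u$ up to one overall sign, by Appendix \ref{s:signs}.
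\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tori}]
For $n=2$, take $T_k^{(2)}=T_k$ and apply Lemma \ref{l:critical}. For $n\ge3$, take $T_k^{(n)}=\wt{T_k}$. It suffices to show that $W_{\wt T}$ has a critical point if and only if $W_T$ has one, where $T=T_k$. Put
\[
V(\chi)=\sum_\beta n_\beta\,\chi(\beta)\,\beta\ \in\ H_2(\CP^2,T)\otimes\K .
\]
The kernel of the boundary map is spanned by the class of a line. So a critical point of $W_T$ is a character $\chi$ with $\chi(\Lambda)=1$ and $V(\chi)\in\K\Lambda$. By Lemma \ref{l:lift}, a critical point of $W_{\wt T}$ is a solution of \eqref{eq:constraint} such that, for some $t\in\K^\times$,
\begin{equation}\label{eq:critlift}
\varepsilon_0V(\chi)=t\Lambda,\qquad\varepsilon_it_i=t\quad\text{for }1\le i\le n-2.
\end{equation}
For $b\in\K^\times$, replacing $\chi(\beta)$ by $b^{m(\beta)}\chi(\beta)$ multiplies $V(\chi)$ by $b$ and $\chi(\Lambda)$ by $b^3$.

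Given a solution of \eqref{eq:critlift}, we rescale so that $\chi(\Lambda)=1$ and obtain a critical point of $W_T$. Conversely, let $\chi$ be a critical point of $W_T$, with $V(\chi)=t_0\Lambda$. Applying $m$ shows that $3t_0$ is the critical value, so $t_0\neq0$ by Lemma \ref{l:critical}. Rescale $\chi$ by $b$ and define the $t_i$ by \eqref{eq:critlift}. Then \eqref{eq:constraint} becomes $\pm b^{n+1}t_0^{n-2}=1$, which has a solution $b\in\K^\times$.
\end{proof}

\section{Linear independence}\label{s:indep}

We can now combine the two previous sections. For a prime $\ell$ that divides some $a_k$, let $k(\ell)$ be the least such index $k\ge0$. Each index occurs for only finitely many primes. By Lemma \ref{l:primes}, we can choose primes $\ell_1,\ell_2,\dots$, all different from $3$, such that the indices $k_i=k(\ell_i)$ are strictly increasing. Fix $n\ge2$ and put
\[
\nu_j=\mu_{\ell_j}-\mu_0 .
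\]

\begin{lemma}\label{l:triangular}
There are $H_1,H_2,\ldots\in C^\infty(\CP^n)$ and real numbers $b_{ji}$ such that $\nu_j(\phi^t_{H_i})=b_{ji}\,t$ for all $t\in\R$, with $b_{ii}>0$ and $b_{ji}=0$ for $j>i$.
\end{lemma}

\begin{proof}
Let $L_i=T^{(n)}_{k_i-1}$. The integer $a_{k_i-1}a_{k_i}$ is non-zero and is divisible by $\ell_i$. It is not divisible by $\ell_j$ for $j>i$, because $k_j>k_i$.

By Propositions \ref{p:tori} and \ref{p:notheavy}, there is $H_i$ with $H_i|_{L_i}=0$ and $\zeta_{\ell_i}(H_i)>0$. By Proposition \ref{p:tori} and Corollary \ref{c:if}, $L_i$ is heavy over $\K_0$, and over $\K_{\ell_j}$ for $j>i$. So $\zeta_0(H_i)=0$ and $\zeta_{\ell_j}(H_i)=0$ for $j>i$, by \eqref{eq:superheavy}. In view of \eqref{eq:muzeta}, we can take $b_{ji}=\zeta_{\ell_j}(H_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For each $N$, the matrix $(b_{ji})_{i,j\le N}$ is triangular with non-zero diagonal. Hence the $\nu_j$ are linearly independent.

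The torus $T_0^{(n)}$ is heavy over $\K_0$ and over every $\K_{\ell_j}$, since $a_0a_1=1$. Choose $H$ that vanishes on it and has $\langle H\rangle\neq0$. By \eqref{eq:superheavy} and \eqref{eq:muzeta}, all the $\nu_j$ vanish on $\phi_H^1$, while $\mu_0(\phi_H^1)\neq0$. So $\mu_0$ is not in the span of the $\nu_j$. The Lipschitz property is part of Theorem \ref{t:EP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:flats}]
Define $\Phi:\R^N\to\Ham(\CP^n)$ by $\Phi(t)=\phi_{H_1}^{t_1}\circ\cdots\circ\phi_{H_N}^{t_N}$. Hofer's metric $d_{\rm Hof}$ is bi-invariant, so
\[
d_{\rm Hof}(\Phi(t),\Phi(t'))\le\sum_i(\max H_i-\min H_i)\,|t_i-t_i'| .
\]
Let $D$ bound the defects of $\nu_1,\dots,\nu_N$. Then $|\nu_j(\Phi(t))-\sum_ib_{ji}t_i|\le ND$ for $j\le N$. Each $\nu_j$ is $2$-Lipschitz, so
\[
2\,d_{\rm Hof}(\Phi(t),\Phi(t'))\ge\max_{j\le N}\Big|\sum_{i\le N}b_{ji}(t_i-t_i')\Big|-2ND .
\]
The matrix $(b_{ji})_{i,j\le N}$ is invertible, so $\Phi$ is a quasi-isometric embedding.
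\end{proof}

\appendix

\section{Signs}\label{s:signs}

We use the canonical orientations of \cite{Zap15}. Changing the spin structure on a torus multiplies each monomial of its potential by the value of a character $\Gamma\to\{\pm1\}$. This does not affect the existence of critical points, so any convenient spin structure may be used. Signs enter the argument in two places.

\subsection{The comparison with the cotangent bundle}

The orientation line of an orbit is the determinant line of a Cauchy--Riemann operator on a plane. Changing the trivialization along the orbit amounts to gluing in a complex linear operator on a sphere, which is canonically oriented. So the orientation lines of an inner orbit in $M$ and in $T^*T$ are canonically identified. A curve contained in $U$ has the same linearized operator in both manifolds, and therefore the same sign. This justifies the description of $d_0$ and $\CO_0$ in Section \ref{s:local}. Since $T$ is parallelizable, the twisting in the general form of Viterbo's theorem \cite{Abo15} is trivial in Lemma \ref{l:viterbo}.

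\subsection{Lifted discs}

Trivialize the principal bundle $\wt T\to T$. Give $\wt T$ the product of the spin structure of $T$ and the one induced by the invariant framing of the fiber.

For a disc $u$ in case (1) of Lemma \ref{l:lift}, the generators of the torus action are holomorphic and nowhere zero along $u$. They identify the vertical part of the linearized problem with the trivial problem on $(\C^{n-2},\R^{n-2})$, compatibly with the framing. Its kernel is the Lie algebra of the torus, which evaluation maps identically to the tangent space of the fiber. The quotient problem is that of $\bar u$.

Orientations of determinant lines are multiplicative in such an exact sequence, up to a sign depending only on the ranks and indices. These are the same for all the discs in case (1). So the signs of $u$ and $\bar u$ differ by a constant $\varepsilon_0$.

\end{document}
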